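\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EO}{\widehat{\mathcal G}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\be}{\mathbf e}
\newcommand{\sS}{\mathsf s}
\newcommand{\sT}{\mathsf t}
\newcommand{\sZ}{\mathsf z}
\newcommand{\inp}{\mathrm{in}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ev}{ev}
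\DeclareMathOperator{\Emb}{Emb}

\begin{document}
\title[RAAG embeddings: an exact criterion and its undecidability]{RAAG embeddings in hierarchically hyperbolic groups: an exact criterion and its undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oh and Park obstruct embeddings of right-angled Artin groups (RAAGs) into the hierarchically hyperbolic groups of their class $\Omega$, and give a complete criterion in rank at most two. We sharpen their obstruction to a necessary and sufficient condition in every rank. We then prove that no effective criterion exists: there is a single RAAG of dimension $8$ whose RAAG subgroups form a $\Sigma^0_2$-complete set. In particular, the embedding problem for RAAGs is undecidable, and no computably enumerable family of obstructions is complete.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

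\section{Introduction}

The \emph{right-angled Artin group (RAAG)} $\A(\Gamma)$ has one generator for each vertex of the simplicial graph $\Gamma$ and one commutation relation for each edge. For a group $G$, we study the set
\[\Emb(G)=\{\Lambda \text{ a finite graph}\mid \A(\Lambda)\text{ embeds into }G\}.\]
Write $\Lambda\le\Delta$ if $\Lambda$ is isomorphic to an induced subgraph of $\Delta$. When $G=\A(\Gamma)$, Kim and Koberda \cite{KK13} showed that $\Lambda\le\Gamma^e$ is sufficient and $\Lambda\le(\Gamma^e)_k$ is necessary for $\Lambda\in\Emb(G)$, where $\Gamma^e$ is the extension graph and $(\Gamma^e)_k$ is its clique graph.

Oh and Park \cite{OP26} extended these results to a class $\Omega$ of hierarchically hyperbolic groups (HHGs) containing mapping class groups and compact special groups. The role of $\Gamma^e$ is played by their \emph{expanded core graph} $\EO$. Their main theorem says that $\Lambda\in\Emb(G)$ implies $\Lambda\le\EO_k$. In rank at most two, they prove that $\Lambda\in\Emb(G)$ if and only if $\Lambda\le\EO$ \cite[Theorems~1.3 and~1.4]{OP26}. This paper concerns complete criteria in higher rank.

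\subsection*{A criterion in every rank}
A \emph{pattern} for $\Lambda$ in a graph $\Delta$ assigns a nonempty finite clique $K_v$ of $\Delta$ to each vertex $v$ of $\Lambda$, so that $K_u\cup K_v$ is a clique whenever $u$ and $v$ are adjacent. A \emph{weighting} $\nu$ consists of nonzero integers $\nu(v,y)$ for $y\in K_v$. It defines a homomorphism
\[\phi_\nu\colon\A(\Lambda)\to\A(\Delta),\qquad v\mapsto\prod_{y\in K_v}y^{\nu(v,y)}.\]
The pattern is \emph{faithful} if $\phi_\nu$ is injective for some $\nu$.

\begin{theorem}[Exact criterion, Theorem~\ref{thm:criterion}]\label{thm:A}
Let $G$ be virtually in $\Omega$, of any rank. Then $\A(\Lambda)$ embeds into $G$ if and only if there is an induced embedding $\Lambda\to\EO_k$ which is a faithful pattern in $\EO$.
\end{theorem}

Forgetting faithfulness gives the obstruction of Oh and Park. Theorem~\ref{thm:A} follows quickly from their intermediate RAAGs and an argument of Kim and Koberda. It shows that $\EO$ determines $\Emb(G)$.

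\subsection*{The criterion cannot be made effective}
Faithfulness has the form ``there exist weights such that, for all words, \dots''. One would like to replace it by a condition that can be checked on graphs. For RAAG targets this is the embedding problem; see \cite[Problem~1.4]{CSS08}, \cite{KK13} and \cite[Question~1.1]{LL18}. Our main result shows that neither quantifier can be removed.

\begin{theorem}[Undecidability, Theorem~\ref{thm:main}]\label{thm:B}
For every $d\ge8$ there is a finite graph $\Gamma$ of clique number $d$ such that $\Emb(\A(\Gamma))$ is $\Sigma^0_2$-complete. In particular, no algorithm decides whether a given RAAG embeds into the fixed RAAG $\A(\Gamma)$.
\end{theorem}

This complexity is the largest possible, since $\Emb(G)$ is $\Sigma_2^0$ for every finitely generated group $G$ with solvable word problem.

\begin{corollary}[No complete obstruction, Corollary~\ref{cor:main}]\label{cor:C}
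For every $d\ge8$ there is an HHG $G\in\Omega$ of rank $d$ with the following properties.
\begin{enumerate}
\item No computably enumerable family of obstructions detects all graphs outside $\Emb(G)$.
\item No computable graph $\mathcal X$ satisfies $\Emb(G)=\{\Lambda\mid\Lambda\le\mathcal X\}$.
\item The weights needed in Theorem~\ref{thm:A} have no computable bound in terms of $\Lambda$.
\end{enumerate}
\end{corollary}

Oh and Park ask when their rank-two criterion persists in higher rank \cite[Question~3]{OP26}. By (2), it cannot be restored in general by any computable modification of $\EO$. Our results leave ranks $3$ to $7$ open.

\subsection*{Earlier work}
For triangle-free $\Gamma$, the set $\Emb(\A(\Gamma))$ is decidable by \cite{KK13} and Casals-Ruiz \cite{CR15}. The condition $\Lambda\le\Gamma^e$ is not necessary in general \cite{CDK13,LL18}. Sufficient conditions for certain patterns of disjoint cliques to be faithful were found by Lee and Lee \cite{LL16} and, for square-free targets, by Abgrall, Gurieva and Horbez \cite{AGH26}. The last paper records the general problem as open.

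Known undecidability results nearby concern specified subgroups or elements. They include the membership problem in RAAGs \cite{Mih58,Bri13,Kaz26}, the isomorphism problem for their finitely presented subgroups \cite{Bri13}, and free generation by given integer matrices \cite{Mat26}. Here all homomorphisms must be excluded at once. The closest precedent is Kunc's theorem that the existence of an embedding between two trace monoids is undecidable \cite{Kun04}. His weak morphisms are the monoid counterpart of patterns, and his theorem suggested looking for undecidability here.

Our construction uses Higman's embedding theorem \cite{Hig61}, Mihailova's fibre product \cite{Mih58}, and edge generators like those of Bestvina--Brady groups \cite{DL99}. It also adjoins a centralizing stable letter to detect membership, a device used in \cite{Kaz26} as well.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects background, and Section~\ref{sec:criterion} proves Theorem~\ref{thm:A}. In Section~\ref{sec:automaton} we build patterns for which a weighting determines an input to an automaton and an accepting run gives an element of the kernel. In Section~\ref{sec:frames} we enlarge the source and the target so that every embedding is forced to follow a prescribed pattern. Section~\ref{sec:undecidable} combines the two constructions, and Section~\ref{sec:questions} lists further questions.

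\section{Preliminaries}\label{sec:prelim}

A clique is a possibly empty set of pairwise adjacent vertices, and $\omega(\Gamma)$ is the largest size of a clique in $\Gamma$. Two disjoint vertex sets are \emph{joined} if each vertex of one is adjacent to each vertex of the other. We write $F(X)$ for the free group on $X$.

\subsection{Standard subgroups and centralizers}
A set $S$ of vertices generates the RAAG $\gen S$ on the induced subgraph. Killing all other vertices gives a retraction $r_S$ onto $\gen S$, and $\gen S\cap\gen T=\gen{S\cap T}$. The support $\supp(g)$ is the smallest $S$ with $g\in\gen S$. An element is \emph{cyclically reduced} if it is shortest in its conjugacy class. By the normal form theorem, a \emph{power map} $v\mapsto v^{n_v}$ with all $n_v\neq0$ is an injective endomorphism.

Servatius's centralizer theorem \cite{Ser89} says that the centralizer of a cyclically reduced element $g\ne1$ is $\gen{u_1}\times\dots\times\gen{u_j}\times\gen L$. Here $L$ is the set of vertices adjacent to every vertex of $\supp(g)$, and the $u_i$ are cyclically reduced elements whose supports are pairwise joined and partition $\supp(g)$.

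\begin{lemma}\label{lem:basic}
The following hold in a RAAG.
\begin{enumerate}
\item If $\supp(g)$ is a nonempty clique $K$, then the centralizer of $g$ is $\gen{\bigcap_{y\in K}\st(y)}$.
\item A cyclically reduced element that is conjugate into $\gen S$ lies in $\gen S$.
\item Every abelian subgroup is conjugate into a subgroup $\gen{u_1,\dots,u_k}$ consisting of cyclically reduced elements, where the supports of the $u_i$ are nonempty and pairwise joined.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is a case of Servatius's theorem. In (2), the element $g$ is conjugate to $r_S(g)$, which is shorter unless $g\in\gen S$. For (3), conjugate a nontrivial abelian subgroup so that it contains a cyclically reduced $g\ne1$. It then lies in the centralizer described above. Apply induction on the number of vertices to its projection to $\gen L$.
\end{proof}

\subsection{HNN extensions}
If $X$ is an independent set of vertices, then $\A(\Gamma)$ is the multiple HNN extension of $\A(\Gamma\setminus X)$ in which each $x\in X$ centralizes $\gen{\lk(x)}$.

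\begin{lemma}\label{lem:britton}
Let $X$ be an independent set in each of the graphs $\Lambda$ and $\Delta$. Let $\phi\colon\A(\Lambda\setminus X)\to\A(\Delta\setminus X)$ be injective, with $\phi^{-1}\gen{\lk_\Delta(x)}=\gen{\lk_\Lambda(x)}$ for all $x\in X$. Then the extension of $\phi$ by $x\mapsto x$ is injective, and under it the preimage of $\A(\Delta\setminus X)$ is $\A(\Lambda\setminus X)$.
\end{lemma}
\begin{proof}
Words without a pinch are sent to words without a pinch, so Britton's lemma applies.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $X$ be an independent set in $\Gamma$, and let $s_1,\dots,s_r\in X$. Take copies of $\Gamma\setminus X$ numbered $0,\dots,r$, and glue copy $i-1$ to copy $i$ by the identity of $\lk(s_i)$. The RAAG on the resulting graph embeds into $\A(\Gamma)$.
\end{lemma}
\begin{proof}
The kernel of $r_X$ acts on the Bass--Serre tree with quotient the Cayley tree of $F(X)$. It is therefore a tree product of copies of $\A(\Gamma\setminus X)$, amalgamated over $\gen{\lk(s)}$ along each edge labelled $s$. The RAAG in question is the product over the subtree with vertices $1,s_1,s_1s_2,\dots,s_1\cdots s_r$.
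\end{proof}

\subsection{The class \texorpdfstring{$\Omega$}{Omega}}
The class $\Omega$ and the graph $\EO$ are defined in \cite[Definitions~3.12 and~5.1]{OP26}. The vertices of $\EO$ are the axial directions on minimal unbounded domains, and its edges record orthogonality, so the rank of the structure is $\omega(\EO)$. The vertices of $\EO_k$ are the nonempty cliques of $\EO$, and two of them are adjacent when their union is a clique. We need only the following facts.

\begin{proposition}[Oh--Park]\label{prop:OP}
Let $G$ be virtually in $\Omega$.
\begin{enumerate}
\item For each finite $F\subseteq G$ there are $N>0$, a finite graph $\Delta\le\EO$ and an embedding $\A(\Delta)\to G$ such that each $g^N$ with $g\in F$ is the image of an element supported on a clique \cite[Corollary~4.3 and Lemma~5.9]{OP26}.
\item If $\Delta\le\EO$ is finite, then $\A(\Delta)$ embeds into $G$. This is the implication in \cite[Theorem~6.4]{OP26} whose proof does not use the rank.
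\end{enumerate}
Moreover, for each finite graph $\Gamma$, the group $\A(\Gamma)$ has a structure in $\Omega$ with $\EO\cong\Gamma^e$, and hence of rank $\omega(\Gamma)$ \cite[Propositions~3.10, 3.13 and~5.8]{OP26}.
\end{proposition}

\subsection{Computability}
A set is $\Sigma^0_2$ if it has the form $\{n\mid\exists N\,\forall k\ \Psi(n,N,k)\}$ with $\Psi$ computable. It is \emph{$\Sigma^0_2$-complete} if, in addition, every $\Sigma^0_2$ set reduces to it by a computable function. Such sets exist, and neither they nor their complements are computably enumerable \cite{Soa87}. Fix one, $\cN\subseteq\mathbb N$, and a computable relation $\Phi$ on $\Z^3$ such that, for $n\in\mathbb N$,
\[n\notin\cN\iff\text{for every $N\ge1$ there is $k\in\Z$ with }\Phi(n,N,k).\]

\section{The embedding criterion}\label{sec:criterion}

\begin{theorem}\label{thm:criterion}
For $G$ virtually in $\Omega$ and a finite graph $\Lambda$, the following are equivalent:
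\begin{enumerate}
\item $\A(\Lambda)$ embeds into $G$;
\item $\Lambda$ has a faithful pattern in $\EO$;
\item $\Lambda$ has a faithful pattern in $\EO$ which is an induced embedding into $\EO_k$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (1), and apply Proposition~\ref{prop:OP}(1) to the images of the generators. After precomposing with a power map, we obtain an embedding $\A(\Lambda)\to\A(\Delta)$, with $\Delta\le\EO$, under which each generator is supported on a nonempty clique. These cliques form a pattern by Lemma~\ref{lem:basic}(1). This proves (2).

To deduce (3) we follow \cite{KK13}. Choose a faithful pattern minimizing $\sum_v|K_v|$, with $\phi_\nu$ injective. By injectivity, distinct vertices $u,v$ are adjacent exactly when $K_u\cup K_v$ is a clique. Suppose that $K_u=K_v$ with $u\ne v$, so that $\st(u)=\st(v)$. Pick $y\in K_v$. The endomorphism sending $v$ to $v^{\nu(u,y)}u^{-\nu(v,y)}$ and fixing the other generators is a composite of transvections and a power map, so it is injective. Precomposing $\phi_\nu$ with it removes $y$ from $K_v$, contrary to minimality.

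Finally, (3) implies (1) by Proposition~\ref{prop:OP}(2), applied to the subgraph induced by $\bigcup_vK_v$.
\end{proof}

We will need a strengthening of injectivity.

\begin{definition}
A weighting $\nu$ of a pattern in $\Delta$ is \emph{tight} if $\phi_\nu^{-1}\gen J=\gen{v\mid K_v\subseteq J}$ for every clique $J$ of $\Delta$.
\end{definition}

Taking $J=\varnothing$ shows that $\phi_\nu$ is then injective. Both tightness and faithfulness are unaffected when $\Delta$ is replaced by a graph containing it as an induced subgraph.

\section{Patterns that simulate an automaton}\label{sec:automaton}

In this section we construct, computably in $n$, a pattern which has a tight weighting if $n\in\cN$ and is not faithful if $n\notin\cN$.

\subsection{A membership problem with a parameter}
For $\tau=(\tau_1,\tau_2)\in\Z^2$, let $V_\tau$ be the kernel of the homomorphism $F(a,b)\to\Z$ given by $a\mapsto\tau_1$, $b\mapsto\tau_2$.

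\begin{lemma}\label{lem:group}
There are a finite presentation $Q=\gen{Z\mid\mathcal R}$ with $a,b\in Z$, a subset $Z_0\subseteq Z$, and a computable sequence of words $w_n$ in $Z^{\pm1}$ with the following properties. Let $Q_\tau\le Q$ be generated by the images of $Z_0$ and $V_\tau$.
\begin{enumerate}
\item If $n\notin\cN$, then $w_n\in Q_\tau$ for every $\tau\in\Z^2$.
\item If $n\in\cN$, then $w_n\notin Q_{(1,N)}$ for some $N\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $(p,q)\ne(0,0)$ put $h(p,q)=\max(|p|,|q|)/\gcd(p,q)$. Let the free group $F$ on $a,b,g_1,\dots,g_4$ act on the set $\mathcal O$ of tuples $(n,p,q,k,\varepsilon)\in\Z^4\times\{0,1\}$ as follows.
\begin{itemize}
\item The generators $a,b,g_1$ add $1$ to $p,q,k$, respectively, and $g_2$ adds $\varepsilon$ to $n$.
\item The generator $g_3$ flips $\varepsilon$ if $(p,q)\ne(0,0)$ and $\Phi(n,h(p,q),k)$ holds. It fixes all other tuples.
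\item The generator $g_4$ always flips $\varepsilon$.
\end{itemize}
The action is computable and transitive. Hence $\Z^{(\mathcal O)}\rtimes F$ has solvable word problem, and it is generated by $F$ and the basis vector $g_0$ at $(0,0,0,0,1)$. Higman's theorem \cite{Hig61} states that every finitely generated, recursively presented group embeds into a finitely presented group. Let $Q$ be such an overgroup, and include $a,b,g_0,\dots,g_4$ among its generators $Z$. Put $Z_0=\{g_0,g_1,g_2,g_3\}$ and $w_n=g_4g_2^ng_0g_2^{-n}g_4^{-1}$. Thus $w_n$ is the basis vector at $(n,0,0,0,0)$.

A basis vector lies in $Q_\tau$ exactly when its index lies in the orbit of $(0,0,0,0,1)$ under $\gen{V_\tau,g_1,g_2,g_3}$. Call $n$ \emph{good} if $\Phi(n,h(p,q),k)$ holds for some $k$ and some nonzero $(p,q)$ with $p\tau_1+q\tau_2=0$. The orbit consists of the tuples with $p\tau_1+q\tau_2=0$ for which $\varepsilon=1$ or $n$ is good. So $w_n\in Q_\tau$ if and only if $n$ is good. The equation $p\tau_1+q\tau_2=0$ always has a nonzero solution, and for $\tau=(1,N)$ all its nonzero solutions have $h(p,q)=N$. Both claims now follow from the choice of $\Phi$.
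\end{proof}

\subsection{The automaton}
Let $\bar Z$ be a copy of $Z$, let $c,c'$ be new symbols, and let $\flat$ be the unreduced word $aa^{-1}$. The automaton $\cA_n$ is the labelled graph with vertices $\inp,*,u_1,u_2$ and the following oriented edges:
\begin{itemize}
\item an \emph{input edge} from $\inp$ to $*$ labelled $\flat\,w_n^{-1}\flat$;
\item edges from $*$ to $u_1$ and from $*$ to $u_2$, both labelled $\flat$;
\item a loop at $*$ labelled $x$ for each $x\in Z_0$;
\item loops at $u_1$ labelled $x\bar x$ for $x\in Z$, and $r$ for $r\in\mathcal R$;
\item two loops at $u_2$, labelled $ac$ and $bc'$.
\end{itemize}
In addition, we append to the label of each loop a new symbol of its own. Let $D_3$ be the set of these symbols, and put
\[D_1=Z,\qquad D_2=\bar Z\sqcup\{c\},\qquad D=D_1\sqcup D_2\sqcup D_3,\qquad I=D\sqcup\{c'\}.\]
The factors of $R=F(D_1)\times F(D_2)\times F(D_3)$ are the three \emph{registers}. Set $|x|=x$ for $x\in D$ and $|c'|=c$. A vector $\be\in\Z^I$ defines a homomorphism $\ev_\be\colon F(I)\to R$ by $x\mapsto|x|^{e_x}$. Let $\be_N$ be the vector with entry $N$ at $c'$ and $1$ elsewhere.

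Paths may cross edges in either direction, and we apply $\ev_\be$ to their labels. A path from $\inp$ to $*$ is \emph{$\be$-accepting} if the second register is trivial at every visit to $*$ and the first register is trivial at the end.

\begin{lemma}\label{lem:automaton}
The following hold.
\begin{enumerate}
\item If $n\notin\cN$, then for every $\be\in\Z^I$ some path is $k\be$-accepting for all $k\in\Z$.
\item If $n\in\cN$, then there is $N\ge1$ such that, for each $k\ne0$, no path is $k\be_N$-accepting.
\item If all entries of $\be$ are nonzero, then every nontrivial reduced closed path has nontrivial third register.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\tau=(e_c,e_{c'})$. By Lemma~\ref{lem:group}, the word $w_n$ equals in $F(Z)$ a product of elements of $Z_0^{\pm1}$, elements of $V_\tau$, and conjugates $gr^{\pm1}g^{-1}$ of relators. Cross the input edge and read these factors in turn. Those of the first kind are read by loops at $*$. Those of the second kind are read by excursions to $u_2$. For the third kind, go to $u_1$, follow the loops spelling $g$, then the loop for $r^{\pm1}$, then retrace the loops spelling $g$ and return. Each of these pieces leaves the second register trivial, and the first register is trivial at the end.

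(2) Take $N$ from Lemma~\ref{lem:group}(2), and cut an accepting path at its visits to $*$. Every piece has trivial second register. Since power maps are injective, we may take $k=1$. The first piece writes $w_n^{-1}$ in the first register. A later piece along the input edge writes nothing, and a loop at $*$ writes an element of $Z_0^{\pm1}$. An excursion to $u_1$ writes $(g,\bar g')$ in the first two registers, with $g=g'$ in $Q$. As $g'=1$, the element $g$ is trivial in $Q$. An excursion to $u_2$ writes an element of $V_{(1,N)}$ in the first register. So acceptance gives $w_n\in Q_{(1,N)}$, a contradiction.

(3) The edges that are not loops form a spanning tree, so the third register embeds $\pi_1(\cA_n)$ into $F(D_3)$.
\end{proof}

\subsection{The pattern}\label{sec:pattern}
Let $\Theta$ be a wedge, at a vertex $\theta_0$, of oriented $4$-cycles $p_x$ indexed by $x\in I\sqcup\{o\}$. Let $f_x$ be the first edge of $p_x$. For $x\in I$, put
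\[\lambda_x=p_x\,p_o\,p_x^{-1}p_o^{-1}.\]
Subdivide $\cA_n$ to a simplicial graph $Y$ with a map $\pi\colon Y\to\Theta$, taking edges to edges, so that an edge of $\cA_n$ labelled $x_1^{\pm1}\cdots x_k^{\pm1}$ runs along $\lambda_{x_1}^{\pm1}\cdots\lambda_{x_k}^{\pm1}$. No cancellation is performed. Let $Y'$ be the barycentric subdivision of $Y$. Its vertices are the vertices $\sigma$ and the edges $\epsilon$ of $Y$. Let $\Pi$ be the join of $Y'$, $\Theta$ and the edgeless graphs $D_1,D_2,D_3$. Then
\[\A(\Pi)=\A(Y')\times\A(\Theta)\times R.\]

The set $\cL$ of \emph{letters} consists of the edges of $Y'$ and of $\Theta$, called \emph{moving letters}, and two more symbols $\sS,\sZ$. Each letter $\ell$ has a clique $T(\ell)$ and a set $S(\ell)\supseteq T(\ell)$ of vertices of $\Pi$:
\[\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
\ell&T(\ell)&S(\ell)\\\hline
\{\sigma,\epsilon\},\ \sigma\ne *&\{\sigma,\epsilon\}&\{\sigma,\epsilon,\pi\sigma\}\cup D\\
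\{*,\epsilon\}&\{*,\epsilon\}&\{*,\epsilon,\theta_0\}\cup D_1\cup D_3\\
f=\{\theta,\theta'\}&\{\theta,\theta'\},\text{ and also $|x|$ if $f=f_x$, $x\in I$}&\{\theta,\theta'\}\cup\pi^{-1}(f)\cup D\\
\sS&\{\inp,\theta_0\}&\{\inp,\theta_0\}\\
\sZ&\varnothing&\{*,\theta_0\}\cup D_3
\end{array}\]
Here $\pi^{-1}(f)$ is the set of edges of $Y$ over $f$, which is an independent set of vertices of $Y'$.

Form $\Delta_n$ from $\Pi$ by adding $\cL$ as an independent set of new vertices, with $\ell$ joined to $S(\ell)$, and then a vertex $\sT$ joined to $\cL$. Let $\Lambda_n$ have vertex set $\cL\cup\{\sT\}$ and the single edge $\{\sZ,\sT\}$. The cliques
\[K_\ell=\{\ell\}\cup T(\ell),\qquad K_{\sT}=\{\sT\}\]
have at most four vertices and form a pattern $\mathcal K_n$ for $\Lambda_n$ in $\Delta_n$.

\begin{proposition}\label{prop:pattern}
If $n\notin\cN$, then $\mathcal K_n$ is not faithful. If $n\in\cN$, then $\mathcal K_n$ has a tight weighting.
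\end{proposition}

We first describe how an arbitrary weighting $\nu$ behaves. Put $\phi=\phi_\nu$, and consider the homomorphisms $\delta=r_{\cL}\phi$ and $\mu=r_\Pi\phi$ on $F(\cL)$. Thus $\delta$ is a power map, and $\phi(\ell)=\delta(\ell)\mu(\ell)$ with $\supp\mu(\ell)=T(\ell)$.

For a word $g=\ell_1^{k_1}\cdots\ell_r^{k_r}$ with all $k_i\ne0$, put $b_i=\mu(\ell_1^{k_1}\cdots\ell_i^{k_i})$ and $b_0=1$. The word is \emph{admissible} if $b_{i-1}\in\gen{S(\ell_i)}$ for all $i$. It is \emph{reduced} if consecutive letters $\ell_i$ are distinct.

\begin{lemma}\label{lem:admissible}
If $g$ is admissible, then $\phi(g)=\delta(g)\mu(g)$. If $g$ is reduced and $\phi(g)\in\gen\cL$, then $g$ is admissible and $\mu(g)=1$.
\end{lemma}
\begin{proof}
The first claim follows by commuting $b_{i-1}$ past $\ell_i$ for each $i$ in turn. For the second, the two retractions give $\phi(g)=\delta(g)$ and $\mu(g)=1$. Suppose that $i$ is the first index with $b_{i-1}\notin\gen{S(\ell_i)}$, and put $g'=\ell_i^{k_i}\cdots\ell_r^{k_r}$. The first claim, applied to the preceding prefix, gives $\delta(g')^{-1}b_{i-1}\phi(g')=1$. This word has no pinch in the HNN extension of $\A(\Pi)$ with stable letters $\cL$, contradicting Britton's lemma.
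\end{proof}

\subsection{Following a path}\label{sec:tokens}
Let $\widehat Y$ be obtained by cutting each edge $\epsilon=\{\sigma,\sigma'\}$ of $Y$ into three. Name the four vertices along it
\[(\sigma,\pi\sigma),\qquad(\epsilon,\pi\sigma),\qquad(\epsilon,\pi\sigma'),\qquad(\sigma',\pi\sigma'),\]
and label the three edges by the letters $\{\sigma,\epsilon\}$, $\pi\epsilon$ and $\{\sigma',\epsilon\}$. For a moving letter $\ell$, the table shows the following.
\begin{enumerate}
\item[(a)] A vertex $(y,\theta)$ of $\widehat Y$ satisfies $\{y,\theta\}\subseteq S(\ell)$ if and only if $\ell$ labels an edge at that vertex. This edge is then unique.
\item[(b)] If $\ell'\in\cL$ and $\ell'\ne\ell$, then $S(\ell')$ does not contain both endpoints of $\ell$.
\end{enumerate}

A \emph{configuration at} a vertex $(y,\theta)$ of $\widehat Y$ is an element $y^p\theta^q\rho$ of $\A(\Pi)$ with $p,q\neq0$ and $\rho\in R$. Suppose that $\ell$ labels an edge at $(y,\theta)$. Exactly one endpoint of $\ell$ lies in $\{y,\theta\}$, and there is exactly one rational $k\ne0$ for which right multiplication by $\mu(\ell)^k$ cancels that endpoint. If this $k$ is an integer, the product is a configuration at the other end of the edge. For every other nonzero integer $k$, both endpoints of $\ell$ lie in the support of the product.

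Start at the configuration $\mu(\sS)^m$, where $m\ne0$, and \emph{follow} a path of $\cA_n$ by using the cancelling exponent at each edge of $\widehat Y$. For a fixed path these exponents are fixed rational multiples of $m$. Assume that they are integers.

Only the letters coming from $\Theta$ affect $q$ and $\rho$. Going around $p_x$ multiplies $q$ by some $\chi_x\in\mathbb Q\setminus\{0\}$. For $x\in I$ it also multiplies $\rho$ by $|x|^{\kappa_xq}$, where $q$ is the value on entering the cycle. The rational numbers $\chi_x,\kappa_x$ depend only on $\nu$, and going backwards performs the inverse operation. Along $\lambda_x$, the value of $q$ therefore passes through
\[q,\quad\chi_xq,\quad\chi_o\chi_xq,\quad\chi_oq,\quad q,\]
while $\rho$ is multiplied by $|x|^{\kappa_xq-\kappa_x\chi_oq}$. Consequently, following a path $\gamma$ of $\cA_n$ leads to a configuration with
\begin{equation}\label{eq:registers}
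\rho=\ev_{\be(m)}(\gamma),\qquad\text{where}\qquad e_x(m)=\kappa_x(1-\chi_o)\,\nu(\sS,\theta_0)\,m.
\end{equation}
In both applications below, $\be(m)$ is an integer vector.

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
\emph{Suppose that $n\notin\cN$}, and let $\nu$ be any weighting. Choose $m_0\ne0$ with $\be(m_0)$ integral, and apply Lemma~\ref{lem:automaton}(1) to $\be(m_0)$ to obtain a path $\gamma$. Choose a nonzero multiple $m$ of $m_0$ for which all exponents needed to follow $\gamma$ are integers. Let $g$ be $\sS^m$ followed by the resulting powers of moving letters.

The word $g$ is admissible. Indeed, by (a), the only condition left to check is that the second register is trivial whenever a letter $\{*,\epsilon\}$ is used. These letters are used on entering or leaving $*$ and do not change $\rho$. So the condition holds by \eqref{eq:registers}, because $\gamma$ is accepting. For the same reason, $\mu(g)\in\gen{S(\sZ)}$.

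By Lemma~\ref{lem:admissible}, we have $\phi(g\sZ g^{-1})=\delta(g\sZ g^{-1})\in\gen\cL$, and this element commutes with $\phi(\sT)$. But $g$ has exponent sum $m\ne0$ in $\sS$, so $g\sZ g^{-1}\notin\gen\sZ$. Hence $g\sZ g^{-1}$ does not commute with $\sT$ in $\A(\Lambda_n)$, and $\phi$ is not injective.

\smallskip
\emph{Suppose that $n\in\cN$}, and take $N$ from Lemma~\ref{lem:automaton}(2). Define $\nu$ by
\[\phi(\sT)=\sT,\qquad\delta=\mathrm{id},\qquad\mu(\sS)=\inp\cdot\theta_0,\qquad\mu(\{\sigma,\epsilon\})=\sigma^{-1}\epsilon,\]
and, for an edge $f$ of $\Theta$ oriented from $\theta$ to $\theta'$, by
\[\mu(f)=\begin{cases}\theta^{-1}\theta'x&\text{if }f=f_x,\ x\in D,\\ \theta^{-1}\theta'c^N&\text{if }f=f_{c'},\\ \theta\theta'&\text{if }f=f_o,\\ \theta^{-1}\theta'&\text{otherwise.}\end{cases}\]
Then $\chi_o=-1$ and $\be(m)=2m\be_N$. We claim that
\begin{equation}\label{eq:preimage}
g\in F(\cL)\ \text{ and }\ \phi(g)\in\gen\cL\quad\Longrightarrow\quad g\in\gen\sZ.
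\end{equation}
Otherwise, Lemma~\ref{lem:admissible} gives a reduced admissible word $g=\ell_1^{k_1}\cdots\ell_r^{k_r}\notin\gen\sZ$ with $b_r=1$. Since $\mu(\sZ)=1$, we may assume that $\ell_1\ne\sZ$.

If $\ell_i$ is a moving letter, then $\supp(b_i)$ cannot contain both its endpoints. This is clear for $i=r$, and for $i<r$ it follows from (b) and $b_i\in\gen{S(\ell_{i+1})}$. In particular, $\ell_1$ is not a moving letter. Thus $\ell_1=\sS$, and we put $m=k_1$.

Let $\ell_2,\dots,\ell_{j-1}$ be the maximal, possibly empty, run of moving letters that comes next. By (a) and the preceding paragraph, each of them is used with its cancelling exponent. So $b_1,\dots,b_{j-1}$ are configurations along a path in $\widehat Y$, and this path does not backtrack because $g$ is reduced. As $b_{j-1}\ne1$, we have $j\le r$ and $\ell_j\in\{\sS,\sZ\}$. By admissibility, the path ends at $(\inp,\theta_0)$ or $(*,\theta_0)$, respectively. It therefore follows a reduced path $\gamma$ of $\cA_n$, and \eqref{eq:registers} applies.
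\begin{itemize}
\item If $\ell_j=\sS$, then $\gamma$ is closed, and it is nontrivial since $\ell_2\ne\sS$. By Lemma~\ref{lem:automaton}(3), its third register is nontrivial. This contradicts $b_{j-1}\in\gen{S(\sS)}$.
\item If $\ell_j=\sZ$, then the first register is trivial at the end of $\gamma$. Each arrival at $*$ uses a letter $\{*,\epsilon\}$, so the second register is trivial at each visit. Thus $\gamma$ is $2m\be_N$-accepting, contrary to the choice of $N$.
\end{itemize}
This proves \eqref{eq:preimage}. The restriction of $\phi$ to $F(\cL)$ is injective because $\delta=\mathrm{id}$, so Lemma~\ref{lem:britton} applies with $X=\{\sT\}$.

To prove tightness, let $J$ be a clique of $\Delta_n$ and let $\phi(g)\in\gen J$. If $\sT\in J$, multiply $g$ by a power of $\sT$ so that $\phi(g)\in\gen{J\setminus\{\sT\}}$. In either case Lemma~\ref{lem:britton} now gives $g\in F(\cL)$, and hence $g=r_\cL\phi(g)\in\gen{J\cap\cL}$. Since $\cL$ is independent, either $g=1$ or $g$ is a nontrivial power of one letter $\ell$. In the latter case $K_\ell=\supp\phi(g)\subseteq J$. The reverse inclusion in the definition of tightness is immediate.
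\end{proof}

\subsection{Assembling the targets from one graph}
Call a set of vertices of a finite graph $C$ a \emph{wall} if it contains no clique with $7$ vertices. A \emph{chain over $C$} is obtained from copies $C^0,\dots,C^r$ of $C$ by gluing $C^{i-1}$ to $C^i$ by the identity of a wall $L_i$. The copies containing a given vertex form an interval. Pairwise intersecting intervals have a common point, so every clique of a chain lies in a single copy.

\begin{lemma}\label{lem:linear}
There is a finite graph $C$ with $\omega(C)\le7$ such that, given $n$, one can compute a chain over $C$ containing $\Delta_n$ as an induced subgraph.
\end{lemma}
\begin{proof}
Replace the input edge of $\cA_n$ by two edges $\inp\to u_0\to *$ labelled $\flat$, together with a loop at the new vertex $u_0$ labelled $x$ for each $x\in Z$. Keep $I$ unchanged. The result does not depend on $n$. Let $C$ be the graph built from it in the way that $\Delta_n$ was built from $\cA_n$. We have $\omega(\Pi)\le2+2+3=7$, each $S(\ell)$ contains only cliques of size at most $6$, and cliques containing $\sT$ have size at most $2$. Hence $\omega(C)\le7$.

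Send the input edge of $\cA_n$ along the path through $u_0$ with the same label, and use the identity elsewhere. This induces a map $\zeta$ from the vertices of $\Delta_n$ to those of $C$. No interior vertex of the input edge is sent to $\inp$ or $*$.

In $Y$, let the input edge have vertices $*=\sigma_0,\dots,\sigma_r=\inp$ and edges $\epsilon_1,\dots,\epsilon_r$. Let $U$ consist of the vertices of $\Theta$, the set $D$, the letters coming from $\Theta$, and $\sT$. For $1\le i\le r$, put
\[U_i=U\cup\bigl\{\sigma_{i-1},\ \epsilon_i,\ \sigma_i,\ \{\sigma_{i-1},\epsilon_i\},\ \{\sigma_i,\epsilon_i\}\bigr\},\]
and add $\sS$ to $U_r$. Let $U_0$ consist of $U\cup\{*\}$ and all remaining vertices of $\Delta_n$.

Every edge of $\Delta_n$ lies in some $U_i$, and the sets $U_i$ containing a given vertex are consecutive. On each $U_i$, the map $\zeta$ is an isomorphism onto an induced subgraph of $C$. Moreover, $U_{i-1}\cap U_i=U\cup\{\sigma_{i-1}\}$. A clique in this set either contains no letter and has at most $1+2+3$ vertices, or contains a letter $f$, omits $\sigma_{i-1}$, and again has at most $6$ vertices. So $L_i=\zeta(U_{i-1}\cap U_i)$ is a wall.

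Map $U_i$ by $\zeta$ into the copy $C^i$ of the chain with these walls. The maps agree on overlaps. By injectivity of $\zeta$ on each $U_i$, the image of a vertex lies in $C^j$ only if the vertex lies in $U_j$. We thus obtain an induced embedding.
\end{proof}

\section{Forcing a pattern}\label{sec:frames}

Proposition~\ref{prop:pattern} concerns only homomorphisms of one shape. The next proposition converts it into a statement about all homomorphisms.

\begin{proposition}\label{prop:force}
Let $C$ be a finite graph with $\omega(C)\le7$. There is a finite graph $\Gamma$ with $\omega(\Gamma)=8$ and the following property. Given a chain $\Delta$ over $C$ and a pattern $(K_v)$ for a finite graph $\Lambda$ in $\Delta$, with all $|K_v|\le6$, one can compute a connected, non-complete finite graph $\Lambda^+$ such that:
\begin{enumerate}
\item if the pattern has a tight weighting, then $\A(\Lambda^+)$ embeds into $\A(\Gamma)$;
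\item if $\A(\Lambda^+)$ embeds into $\A(\Gamma)$, then the pattern is faithful.
\end{enumerate}
\end{proposition}

\subsection{The target graph}
Add to $C$ an independent set of vertices $s_L$, one for each wall $L$, with $s_L$ joined to $L$. Let $\mathcal J$ consist of the singletons $\{s_L\}$ and all cliques of $C$ with at most $6$ vertices, including the empty clique. Put $H=6|\mathcal J|$. The \emph{frame} is the connected graph $W$ built as follows, where $i\in\{1,2,3\}$.
\begin{itemize}
\item Take disjoint cliques $M=B_1\sqcup B_2\sqcup B_3$ and $M'=B_1'\sqcup B_2'\sqcup B_3'$. The \emph{blocks} $B_1,B_2,B_3$ have sizes $1,2,3$, and the blocks $B_1',B_2',B_3'$ have sizes $1,2,4$.
\item For each block $B$, add a clique $P_B$ of size $8-|B|$, joined to $B$.
\item Add vertices $x_{i,0}$, with $x_{i,0}$ joined to $B_i\cup B_i'$.
\item For $0\le k<H$, add vertices $y_{i,k}$ and $x_{i,k+1}$. Join $y_{i,k}$ to the two vertices $x_{j,k}$ with $j\ne i$. Join $x_{i,k+1}$ to $x_{i,k}$ and $y_{i,k}$.
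\end{itemize}
The vertices $x_{1,3},x_{1,6},\dots,x_{1,H}$ are the \emph{addresses}. They are pairwise at distance at least $3$ in $W$. Rename them $\alpha_J,\beta_J$ for $J\in\mathcal J$. Let $\Gamma$ be the union of $C$, the vertices $s_L$ and $W$, with $\alpha_J$ and $\beta_J$ both joined to $J$.

All vertices of a block $B$ have the same star, which we denote by $\st(B)$. In $\Gamma$, for $\{i,j,j'\}=\{1,2,3\}$ and $0\le k<H$, we have
\begin{equation}\label{eq:stars}
\begin{aligned}
\st(B_i)\cap\st(B_i')&=\{x_{i,0}\},&\qquad\st(x_{j,k})\cap\st(x_{j',k})&=\{y_{i,k}\},\\
\st(x_{i,k})\cap\st(y_{i,k})&=\{x_{i,k+1}\},&\st(\alpha_J)\cap\st(\beta_J)&=J.
\end{aligned}
\end{equation}
A clique meeting both $W$ and its complement consists of one address and a subset of some $J\in\mathcal J$. Such cliques, and those disjoint from $W$, have at most $7$ vertices. So do the cliques of $W$ that avoid every $P_B$. Hence $\omega(\Gamma)=8$, and the cliques of size $8$ are exactly the six sets $B\cup P_B$.

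\begin{lemma}[Rigidity of the frame]\label{lem:frame}
For every embedding $\psi\colon\A(W)\to\A(\Gamma)$ there is $g\in\A(\Gamma)$ such that $\psi(x)\in g\gen xg^{-1}$ for all addresses $x$.
\end{lemma}
\begin{proof}
\emph{Step 1: each block is sent into a conjugate of a block of the same size.}
Let $B$ be a block. By Lemma~\ref{lem:basic}(3), we may conjugate $\psi\gen{B\cup P_B}\cong\Z^8$ into $\gen{u_1,\dots,u_k}$, where $k\ge8$ and the supports are pairwise joined. Choosing one vertex from each support gives a clique. So $k=8$, and the clique is $\tilde B\cup P_{\tilde B}$ for some block $\tilde B$. At least two of the chosen vertices lie in $P_{\tilde B}$. Hence every vertex of every support is adjacent to a vertex of $P_{\tilde B}$, and so lies in $\tilde B\cup P_{\tilde B}$. Thus $\psi\gen{B\cup P_B}$ has finite index in $\gen{\tilde B\cup P_{\tilde B}}$.

By Lemma~\ref{lem:basic}(1), the elements of $\gen{\tilde B\cup P_{\tilde B}}$ outside $\gen{\tilde B}$ have abelian centralizers. The elements of $\gen B$ have nonabelian centralizers in $\A(W)$, since they commute with $P_B$ and with the vertex $x=x_{i,0}$ joined to $B$. Therefore $\psi\gen B\le\gen{\tilde B}$.

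All nontrivial elements of $\gen{\tilde B}$ have the same centralizer, so $\psi(x)$ centralizes $\gen{\tilde B}$. If $u\in\gen{B\cup P_B}$ and $\psi(u)\in\gen{\tilde B}$, then $u$ commutes with $x$, and so $u\in\gen B$. It follows that $\psi\gen B$ has finite index in $\gen{\tilde B}$, and $|\tilde B|=|B|$.

\smallskip
\emph{Step 2: the cliques $M$ and $M'$.}
Conjugate $\psi$ so that the abelian group $\psi\gen M$ consists of cyclically reduced elements. By Lemma~\ref{lem:basic}(2), we have $\psi\gen{B_i}\le\gen{\tilde B_i}$ for all $i$. Only one block has size $3$, so $\tilde B_3=B_3$. By commutation, $\tilde B_1$ and $\tilde B_2$ meet $\st(B_3)$. They are thus contained in $M$, and their sizes give $\tilde B_i=B_i$. The same argument, using the block of size $4$, gives an element $g$ with
\[\psi\gen{B_i}\le\gen{B_i}\qquad\text{and}\qquad\psi\gen{B_i'}\le g\gen{B_i'}g^{-1}\qquad(i=1,2,3).\]

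\smallskip
\emph{Step 3: we may take $g=1$.}
Fix $i$ and write $x=x_{i,0}$. Then $\psi(x)$ lies in both $\gen{\st(B_i)}$ and $g\gen{\st(B'_i)}g^{-1}$. By Lemma~\ref{lem:basic}(2) and \eqref{eq:stars}, it is conjugate to $x^k$ for some $k\ne0$. Retracting the conjugating elements onto the two stars, we find $h\in\gen{\st(B_i)}$ and $h'\in\gen{\st(B_i')}$ with
\[hx^kh^{-1}=\psi(x)=gh'x^kh'^{-1}g^{-1}.\]
So $h^{-1}gh'$ centralizes $x^k$, and
\[g\in\gen{\st(B_i)}\,\gen{\st(x_{i,0})}\,\gen{\st(B_i')}\qquad(i=1,2,3).\]
The vertices that occur on the right for all three values of $i$ are those of $M\cup M'$. Hence $g\in\gen{M\cup M'}$. Retracting onto this subgroup gives
\[g\in\gen M\,\gen{B_i\cup B_i'}\,\gen{M'}\qquad(i=1,2,3).\]
Using $i=1$, write $g=quq'$ with $q\in\gen M$, $u\in\gen{B_1\cup B_1'}$ and $q'\in\gen{M'}$. Let $r$ be the retraction onto $\gen{B_1\cup B_1'}$. The case $i=2$ gives $r(g)\in\gen{B_1}\gen{B_1'}$. Since $r(g)=r(q)\,u\,r(q')$, also $u\in\gen{B_1}\gen{B_1'}$. Thus $g\in\gen M\gen{M'}$. As $\gen M$ and $\gen{M'}$ are abelian, a further conjugation of $\psi$ by an element of $\gen M$ gives the conclusion of Step~2 with $g=1$.

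\smallskip
\emph{Step 4.}
Now Lemma~\ref{lem:basic}(1) and \eqref{eq:stars} give $\psi(x_{i,0})\in\gen{x_{i,0}}$. By induction on $k$, they also give $\psi(y_{i,k})\in\gen{y_{i,k}}$ and $\psi(x_{i,k+1})\in\gen{x_{i,k+1}}$.
\end{proof}

\subsection{The source graph}
\begin{proof}[Proof of Proposition~\ref{prop:force}]
Let $\Delta$ have walls $L_1,\dots,L_r$, and write $s_i=s_{L_i}$. Apply Lemma~\ref{lem:chain} to $\Gamma$, the independent set $\{s_L\}$ and the sequence $s_1,\dots,s_r$. It gives a graph $\Delta^+$, glued from copies $C^i\cup W^i$ of $C\cup W$, such that $\A(\Delta^+)$ embeds into $\A(\Gamma)$. The copies $C^i$ form $\Delta$. The frames $W^{i-1}$ and $W^i$ share exactly the two addresses of $\{s_i\}$.

Let $W^+=\bigcup_iW^i$, and let $X\subseteq W^+$ be the set of all copies of addresses. It is independent, and the vertices of $W^+\setminus X$ have no neighbours in $\Delta$. The neighbours in $\Delta$ of $x\in X$ form a clique $J(x)$, which is empty if $x$ is an address of some $\{s_L\}$.

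Define $\Lambda^+$ from $\Lambda\sqcup W^+$ by joining $v\in\Lambda$ to $x\in X$ exactly when $K_v\subseteq J(x)$. Each $K_v$ lies in some $C^i$, so $v$ is adjacent to an address. Hence $\Lambda^+$ is connected, and it is clearly not complete.

\smallskip
(1) Let $\nu$ be tight. Then $\phi_\nu^{-1}\gen{J(x)}=\gen{v\mid K_v\subseteq J(x)}$ for all $x\in X$. By Lemma~\ref{lem:britton}, the map $\phi_\nu$ extends to an embedding $\A(\Lambda\cup X)\to\A(\Delta\cup X)$ that is the identity on $\gen X$. We have
\[\A(\Lambda^+)=\A(\Lambda\cup X)*_{\gen X}\A(W^+),\qquad\A(\Delta^+)=\A(\Delta\cup X)*_{\gen X}\A(W^+).\]
Extend by the identity on $\A(W^+)$. On each factor the map is injective and the preimage of $\gen X$ is $\gen X$. By the normal form for amalgams, $\A(\Lambda^+)$ embeds into $\A(\Delta^+)$, and hence into $\A(\Gamma)$.

\smallskip
(2) Let $\psi\colon\A(\Lambda^+)\to\A(\Gamma)$ be an embedding. Each $W^i$ is an induced subgraph of $\Lambda^+$. By Lemma~\ref{lem:frame}, there is $g_i$ such that $\psi$ sends the copy in $W^i$ of each address $x$ to a nontrivial element of $g_i\gen xg_i^{-1}$.

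Let $x$ be one of the two addresses of $\{s_i\}$. Then $g_{i-1}x^pg_{i-1}^{-1}=g_ix^qg_i^{-1}$ for some nonzero $p,q$, and abelianizing gives $p=q$. So $g_{i-1}^{-1}g_i$ lies in $\gen{\st(x)}$ for both addresses. By \eqref{eq:stars}, it is a power of $s_i$, and hence centralizes $L_i$. We therefore have a well-defined homomorphism
\[\eta\colon\A(\Delta)\to\A(\Gamma)\]
that sends the copy in $C^i$ of a vertex $y$ of $C$ to $g_iyg_i^{-1}$.

Let $v$ be a vertex of $\Lambda$. Choose $i$ such that $K_v$ is the copy in $C^i$ of a clique $J\in\mathcal J$. Since $v$ commutes with the copies of $\alpha_J$ and $\beta_J$ in $W^i$, equation \eqref{eq:stars} gives $\psi(v)\in g_i\gen Jg_i^{-1}$. Thus
\[\psi(v)=\eta\Bigl(\prod_{y\in K_v}y^{\nu(v,y)}\Bigr)\]
for some integers $\nu(v,y)$. If $\nu(v,y)=0$, then $\psi(v)$ commutes with the image of the copy of $\alpha_{J\setminus\{y\}}$ in $W^i$. That vertex is not adjacent to $v$ in $\Lambda^+$, which contradicts injectivity. So $\nu$ is a weighting, and the restriction of $\psi$ to $\A(\Lambda)$ equals $\eta\phi_\nu$. Hence $\phi_\nu$ is injective.
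\end{proof}

\section{Undecidability of RAAG embeddings}\label{sec:undecidable}

\begin{theorem}\label{thm:main}
For every $d\ge8$ there is a finite graph $\Gamma$ with $\omega(\Gamma)=d$ such that $\Emb(\A(\Gamma))$ is $\Sigma^0_2$-complete.
\end{theorem}
\begin{proof}
A graph $\Lambda$ lies in $\Emb(\A(\Gamma))$ if and only if there is a tuple of words satisfying the relations of $\A(\Lambda)$ such that every nontrivial element of $\A(\Lambda)$ has nontrivial image. The word problem in RAAGs is uniformly solvable, so this condition is $\Sigma^0_2$.

Take $C$ from Lemma~\ref{lem:linear} and the corresponding $\Gamma$ from Proposition~\ref{prop:force}. Given $n$, regard $\mathcal K_n$ as a pattern in a chain over $C$, and compute $\Lambda_n^+$. If $n\in\cN$, the pattern has a tight weighting by Proposition~\ref{prop:pattern}, so $\A(\Lambda_n^+)$ embeds into $\A(\Gamma)$. If $n\notin\cN$, the pattern is not faithful, so there is no embedding. Thus $n\mapsto\Lambda_n^+$ reduces $\cN$ to $\Emb(\A(\Gamma))$. This settles $d=8$.

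For $d>8$, add a disjoint clique of size $d$ to $\Gamma$. The group $\A(\Lambda_n^+)$ is freely indecomposable and nonabelian. By the Kurosh subgroup theorem, it embeds into $\A(\Gamma)*\Z^d$ only if it embeds into $\A(\Gamma)$. So the same reduction works.
\end{proof}

\begin{corollary}\label{cor:main}
Let $\Gamma$ be as in Theorem~\ref{thm:main}, and give $G=\A(\Gamma)$ a structure in $\Omega$ with $\EO\cong\Gamma^e$.
\begin{enumerate}
\item Every computably enumerable set of finite graphs disjoint from $\Emb(G)$ omits infinitely many graphs outside $\Emb(G)$.
\item No computable graph $\mathcal X$ satisfies $\Emb(G)=\{\Lambda\mid\Lambda\le\mathcal X\}$.
\item There is no computable function $f$ such that every $\Lambda\in\Emb(G)$ has a pattern in $\EO$ and a weighting $\nu$ with $\phi_\nu$ injective and all $|\nu(v,y)|\le f(\Lambda)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Neither $\Emb(G)$ nor its complement is computably enumerable. This gives (1). It also gives (2), because the finite induced subgraphs of a computable graph can be enumerated.

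Suppose that $f$ as in (3) exists, and let $\Lambda$ have $k$ vertices. A pattern for $\Lambda$ involves at most $dk$ vertices of $\Gamma^e$. It is decidable whether a finite graph is an induced subgraph of $\Gamma^e$ \cite[Theorem~3.5]{CR15}. So we can list, up to isomorphism, the finitely many patterns with weights bounded by $f(\Lambda)$. By Theorem~\ref{thm:criterion}, we have $\Lambda\notin\Emb(G)$ exactly when all the listed homomorphisms have nontrivial kernel. Searching for kernel elements would then enumerate the complement of $\Emb(G)$, a contradiction.
\end{proof}

\section{Further questions}\label{sec:questions}

The set $\Emb(\A(\Gamma))$ is decidable when $\omega(\Gamma)\le2$, and it can be $\Sigma^0_2$-complete once $\omega(\Gamma)\ge8$. We do not expect the value $8$ to be optimal.

\begin{question}
What is the least clique number of a graph $\Gamma$ for which $\Emb(\A(\Gamma))$ is undecidable? Is it $3$?
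\end{question}

Theorem~\ref{thm:A} applies to mapping class groups. The proof of Theorem~\ref{thm:B} does not, because it relies on a target designed to contain a rigid frame.

\begin{question}
Is there a finite-type surface $S$ for which $\Emb(\mathrm{MCG}(S))$ is undecidable?
\end{question}

Finally, our reduction fixes the target and varies the source.

\begin{question}
Is there a finite graph $\Lambda$ such that no algorithm decides, given $\Gamma$, whether $\A(\Lambda)$ embeds into $\A(\Gamma)$?
\end{question}

\end{document}
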